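# SPADES and ReLU networks with biases and signed weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the estimation of one-hidden-layer ReLU networks from noisy observations with Gaussian design, under no nondegeneracy assumption. We show that a network of any width, with at most $s$ output weights of the minority sign and at most $s$ distinct biases, can be estimated to $L_2$ accuracy $\varepsilon$ in time $(d/\varepsilon)^{O(s)}$. In particular, every network of width $k$, with arbitrary signs and biases, can be learned in time $(d/\varepsilon)^{O(k)}$. Earlier bounds of this type required zero biases, and were either exponential in the width or restricted to positive weights. The results follow from an oracle inequality for an estimator that applies singular value thresholding, which can be written in SPADES form, repeatedly to build its own dictionary. We also prove that the order of the exponent is optimal, both in $d$ and in $1/\varepsilon$, among procedures based on correlations.

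*Key words:* Hermite expansion, neural networks, oracle inequalities, soft thresholding, statistical queries, tensor trains.

## 1. Introduction

Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent copies of a pair $(X,Y)$, where $X\sim N(0,I_d)$, $\mathbb E(Y|X)=f(X)$ and $\operatorname{Var}(Y|X)\le1$. We suppose that $f$ is a ReLU network with one hidden layer,

$$
f(x)=w_0+\sum_{i=1}^k w_i\,(v_i\cdot x-b_i)_+,\qquad |v_i|=1,\quad \sum_{i=1}^k|w_i|\le1,\quad |f(0)|\le 1. \tag{1.1}
$$

Here $|\cdot|$ is the Euclidean norm, and all the parameters are unknown. Denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and inner product of $L_2(N(0,I_d))$. The goal is to compute $\widehat f$ with $\|\widehat f-f\|\le\varepsilon$. A polynomial number of observations suffices, so the issue is the running time. The best known results concern three situations.

* *Narrow networks without biases.* Suppose that all $b_i=0$. The algorithm of [7] is polynomial in $d$ and exponential in $k/\varepsilon$. Time polynomial in $d/\varepsilon$ for fixed $k$ was obtained in [6], and improved to $(dk/\varepsilon)^{O(k)}$ by Diakonikolas and Kane [10]. Correlational statistical query algorithms need $d^{\Omega(k)}$ [12].

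* *Positive networks without biases.* Suppose also that all $w_i\ge0$. After the partial results of [12, 9, 11], time polynomial in $d$, $k$ and $1/\varepsilon$ was recently achieved by Diakonikolas, Diakonikolas, Wang and Zarifis [8] and by Zheng [20].

* *Nondegenerate networks with biases.* Awasthi, Tang and Vijayaraghavan [2] asked whether polynomial time is possible in the presence of biases. They showed that it is when, for a fixed $l$, the tensors $v_i^{\otimes l}$ are linearly independent and well conditioned.

For the whole class (1.1), fully polynomial time is excluded under a cryptographic assumption [17]. To our knowledge, two basic questions have remained open. Can networks of fixed width with biases be learned in time polynomial in $d/\varepsilon$, with no condition on the $v_i$? And does the exponent really depend on the width once both signs occur? For a network with just one negative weight, the bound available from the results above is still exponential in $k$.

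In this paper we answer both questions. Let $k_+$ and $k_-$ be the numbers of positive and negative weights among $w_1,\dots,w_k$. We prove that time $(d/\varepsilon)^{O(s)}$ suffices whenever $\min(k_+,k_-)\le s$ and the biases take at most $s$ values. The width does not enter this bound. The choice $s=k$ extends the theorem of [10] to arbitrary biases, and the choice $s=1$ already contains the positive networks without biases. As in [10], the estimator is a polynomial that can be evaluated efficiently, rather than a network.

Our selection step, a thresholding of singular values, can be written in the form of the SPADES estimator of Bunea, Tsybakov, Wegkamp and Barbu [4]. They select the components of a mixture density by an $\ell_1$-penalized quadratic criterion, in which the Gram matrix is known and only the linear term is estimated. Two features of this idea matter here. First, no empirical Gram matrix is needed. For polynomials of high degree, whose fourth moments can be exponentially large, that matrix would be unreliable. Second, a penalty at the noise level selects few elements and certifies that all the others have small correlation with the target. We apply the criterion once for each degree, and use the selected polynomials to generate the candidates of the next degree.

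Section 2 defines the estimator and Section 3 proves an oracle inequality that is valid for every network. Raising the order of a moment tensor by one and then projecting is due to Li and Liu [16], and was developed in [11]. We store polynomials as tensor trains and compress them by the rounding procedure of Oseledets [18]. That such truncations nearly preserve overlaps with tensors of low rank is also used in [3]. We claim no novelty for this general plan or for the positive case of [8, 20].

Section 4 contains the main new argument. We show that a polynomial rejected by tests with $O(s)$ additional degrees stays irrelevant at all higher degrees. Negative weights are removed by an annihilating polynomial, a classical device in the method of moments; see, for example, [19]. It takes the place of the Schur polynomials of [10], which require a bound on the total width. Biases are handled by using the identity $|v_i|^2=1$ to vary the Hermite degree while the polynomial in $v_i$ stays fixed. As in [2], it is important that consecutive Hermite polynomials have no common zero.

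Section 5 gives a matching lower bound $(d/\varepsilon)^{\Omega(s)}$ for correlational algorithms. It also shows that neither of our two conditions can be dropped for such algorithms.

## 2. Definition of the estimator

We count arithmetic operations on real numbers, and allow square roots and singular value decompositions at polynomial cost.

### 2.1. Polynomials

Let $\mathcal P_t$ be the space of homogeneous polynomials $p(z)=\sum_{|\alpha|=t}p_\alpha z^\alpha$ on $\mathbb R^d$, with the Bombieri norm

$$
\|p\|_B^2=\sum_\alpha p_\alpha^2\,\frac{\alpha!}{t!}.
$$

This is the Euclidean norm of the symmetric tensor that represents $p$. Since symmetrization is an orthogonal projection, $\|pq\|_B\le\|p\|_B\|q\|_B$. Put $\ell_u(z)=u\cdot z$. Then $p(u)=\langle p,\ell_u^t\rangle_B$, so that $|p(u)|\le\|p\|_B$ for $|u|=1$.

Let $He_m$ be the monic Hermite polynomials, $h_m=He_m/\sqrt{m!}$, and $\varphi$ the standard normal density. The map

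$$
Hp(x)=\frac1{\sqrt{m!}}\sum_{|\alpha|=m}p_\alpha\prod_{j=1}^d He_{\alpha_j}(x_j)
$$

is an isometry from $\mathcal P_m$ onto the $m$th Hermite subspace, and $H\ell_u^m(x)=h_m(u\cdot x)$ for $|u|=1$.

Two integrations by parts show that, for $m\ge2$, the $m$th Hermite coefficient of $y\mapsto(y-b)_+$ is $\varphi(b)h_{m-2}(b)/\sqrt{m(m-1)}$. Hence the component of $f$ of degree $m\ge2$ is

$$
f^{[m]}=\frac{HT_m}{\sqrt{m(m-1)}},\qquad T_m=\sum_{i=1}^k w_i\varphi(b_i)h_{m-2}(b_i)\,\ell_{v_i}^m. \tag{2.1}
$$

For $p\in\mathcal P_m$, $m\ge 2$, define

$$
\Lambda(p)=\sqrt{m(m-1)}\,\langle f,Hp\rangle=\langle T_m,p\rangle_B=\sum_{i=1}^k w_i\varphi(b_i)h_{m-2}(b_i)\,p(v_i). \tag{2.2}
$$

We will use the Cramér–Indritz inequality $|h_m(b)|\le e^{b^2/4}$, valid for all $m\ge0$ and $b\in\mathbb R$ [14]. It gives

$$
\varphi(b)|h_m(b)|\le e^{-b^2/4},\qquad \varphi(b)h_m^2(b)\le1. \tag{2.3}
$$

A vector $\Psi\in\mathcal P_t^D$ is called *Bessel* if $\|a\cdot\Psi\|_B\le|a|$ for all $a\in\mathbb R^D$. In this case $|\Psi(u)|\le1$ for $|u|=1$, and $U^\top\Psi$ is Bessel whenever $U$ has orthonormal columns. The vector $\Psi\otimes z$ of all products $\psi_a z_j$ is also Bessel. Indeed, $\sum_j z_j(a_j\cdot\Psi)$ is the symmetrization of a tensor of squared norm $\sum_j\|a_j\cdot\Psi\|_B^2$.

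A *train of width $W$* for $\Psi$ is a representation

$$
\Psi(z)^\top=C_1(z_1)C_2(z_2)\cdots C_d(z_d),
$$

where each $C_j$ is a matrix with at most $W$ rows and columns, whose entries are univariate polynomials of degree at most $t$. The following lemma is proved in the Appendix.

**Lemma 1.** *Let $\Psi\in\mathcal P_t^D$ be Bessel and given by a train of width $W$, and let $0<\eta<1$. In time polynomial in $d,t,D,W$ one can compute a Bessel vector $\Psi'\in\mathcal P_t^D$, given by a train of width at most $Dd^2(t+1)^2/\eta^2$, such that $|\Psi(u)-\Psi'(u)|\le\eta$ for all $|u|=1$.*

### 2.2. The criterion

Let $\{e_j\}$ be a dictionary in a Hilbert space, and let $\tilde c_j$ estimate the inner product of $e_j$ with an unknown target. The SPADES criterion of [4], with equal weights $\omega$, is

$$
-2\sum_j\lambda_j\tilde c_j+\Big\|\sum_j\lambda_je_j\Big\|^2+2\omega\sum_j|\lambda_j|. \tag{2.4}
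$$

We need two cases in which the minimizer is explicit. For an orthonormal dictionary, it is obtained by soft thresholding the $\tilde c_j$ at level $\omega$.

In the second case the target is a matrix $G$, the dictionary consists of all rank one matrices of unit norm, and the $\tilde c_j$ are their inner products with an estimate $\widetilde G$. The smallest $\ell_1$ norm of a representation is then the nuclear norm $\|\cdot\|_*$. The solution is obtained by soft thresholding the singular values of $\widetilde G$ at level $\omega$ [5, 15].

### 2.3. The procedure

Fix integers $N,L\ge2$ and numbers $\eta,\omega\in(0,1/2]$. Let $\mathcal M$ be the set of monomials whose degree lies between $2$ and $L$, and put $D^*=2\sqrt{2L}/\omega$. Start from $\Phi_0=1$ and perform the following steps for $t=1,\dots,N$. Empty vectors are allowed.

1. *Extension.* Apply Lemma 1 to $\Phi_{t-1}\otimes z$, and call the result $\Psi_t$.

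2. *Correlation.* Form the list of test polynomials $\theta=q$ and $\theta=\psi' q$, where $q\in\mathcal M$ and $\psi'$ is an entry of $\Psi_t$. Let $G_t=(\Lambda(\psi\theta))$, with rows indexed by the entries $\psi$ of $\Psi_t$ and columns by the tests $\theta$. Compute an estimate $\widetilde G_t$ with error at most $\omega/2$ in Frobenius norm.

3. *Selection.* Minimize (2.4) for $\widetilde G_t$. Let the columns of $U_t$ be an orthonormal basis of the range of the solution, that is, the left singular vectors of $\widetilde G_t$ with singular values above $\omega$. Set $\Phi_t=U_t^\top\Psi_t$. If $\Phi_t$ has more than $D^*$ entries, stop and return $0$.

Finally, let $e_1,\dots,e_M$ be an orthonormal basis of the span of $1,x_1,\dots,x_d$ and the entries of $H\Phi_2,\dots,H\Phi_N$. Put $\omega_0=\sqrt{\eta/(4M)}$ and estimate each $\langle f,e_j\rangle$ within $\omega_0/2$. Our estimator is $\widehat f=\sum_j\widehat\lambda_je_j$, where $\widehat\lambda$ minimizes (2.4) at level $\omega_0$.

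## 3. An oracle inequality

### 3.1. Preliminaries

By (2.2), the procedure uses the data only through estimates of correlations $\langle f,g\rangle$ with $\|g\|\le1$. Each of them is computed from fresh observations by means of the next lemma.

**Lemma 2.** *Let $\|g\|\le1$ and $\zeta,\delta\in(0,1/2)$. From $O(d^2\zeta^{-4}\log(1/\delta))$ observations and evaluations of $g$, one can estimate $\langle f,g\rangle$ within $\zeta$ with probability at least $1-\delta$.*

Let $\mathcal A$ be the event that all the estimates have the accuracy prescribed in Section 2.3.

The next quantity measures how far a polynomial that has small correlations in the tests can matter at a higher degree. Call $g\in\mathcal P_t$ *$\tau$-negligible* if

$$
\|g\|_B\le1,\qquad |\Lambda(gq)|\le\tau,\qquad|\Lambda(g^2q)|\le\tau\quad\text{for all }q\in\mathcal M. \tag{3.1}
$$

The *cancellation modulus* of $f$ is

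$$
\Gamma(\tau)=\sup\big|\Lambda(g\,\ell_u^{m-t})\big|,
$$

where the supremum is over $2\le m\le N$, $1\le t\le m$, $|u|=1$ and all $\tau$-negligible $g\in\mathcal P_t$.

### 3.2. Main results

**Theorem 1.** *For every network (1.1), on the event $\mathcal A$,*

$$
\|\widehat f-f\|^2\le\min_{\deg p\le N}\|p-f\|^2+N\{3\eta+\Gamma(2\omega)\}.
$$

Thus $\widehat f$ competes with all polynomials of degree at most $N$. That space has dimension $\binom{d+N}{N}$, but the cost of the procedure is only polynomial in $N$.

**Theorem 2.** *There is an absolute constant $C$ with the following property. For $0<\delta<1/2$, the procedure can be implemented so that $\mathbb P(\mathcal A)\ge1-\delta$, using at most $B\log(1/\delta)$ observations and operations, where*

$$
B=\big\{(2d)^LN/(\eta\omega)\big\}^C.
$$

*It requests at most $B$ correlations, and accuracy $1/B$ suffices for each of them. One evaluation of $\widehat f$ costs at most $B$ operations.*

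### 3.3. Proofs

We begin with the two properties of the selection step.

**Lemma 3.** *On the event $\mathcal A$ the following holds for every $t\le N$.*

(i) *The vectors $\Psi_t$ and $\Phi_t$ are Bessel, and $\Phi_t$ has at most $D^*$ entries.*

(ii) *If $|a|\le1$ and $U_t^\top a=0$, then $a\cdot\Psi_t$ is $2\omega$-negligible.*

*Proof.* The Bessel property follows by induction from Section 2.1. By (2.2),

$$
G_t=\sum_iw_i\Psi_t(v_i)\,\xi_i^\top,\qquad \xi_i=\big(\varphi(b_i)h_{t+\deg\theta-2}(b_i)\,\theta(v_i)\big)_\theta .
$$

At a unit vector, the squares of the monomials of a given degree sum to at most $1$. Hence (2.3) gives

$$
|\xi_i|^2\le(1+|\Psi_t(v_i)|^2)\sum_{q\in\mathcal M}q(v_i)^2\le2L,
$$

and $\|G_t\|_*\le\sqrt{2L}$. By Weyl's inequality, each singular value of $\widetilde G_t$ above $\omega$ corresponds to a singular value of $G_t$ above $\omega/2$. There are at most $2\|G_t\|_*/\omega\le D^*$ of these, which proves (i).

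For $a$ as in (ii) we have $|a^\top\widetilde G_t|\le\omega$, and therefore $|a^\top G_t|\le2\omega$. Put $g=a\cdot\Psi_t$. Then $\Lambda(gq)$ is a coordinate of $a^\top G_t$, and $\Lambda(g^2q)$ is the inner product of $a$ with a block of coordinates of $a^\top G_t$. This gives (3.1) with $\tau=2\omega$. $\square$

*Proof of Theorem 1.* Fix $2\le m\le N$ and put $\alpha_i=w_i\varphi(b_i)h_{m-2}(b_i)$, so that $\sum_i|\alpha_i|\le1$. For $0\le t\le m$ let

$$
E_t=\sum_{i,j}\alpha_i\alpha_j\,\{\Phi_t(v_i)\cdot\Phi_t(v_j)\}\,(v_i\cdot v_j)^{m-t}.
$$

Then $E_0=\|T_m\|_B^2$ and $E_m=|\lambda|^2$, where $\lambda=\Lambda(\Phi_m)$ is computed entry by entry.

For $|u|=1$, the vectors $\Phi_{t-1}(u)\otimes u$ and $\Psi_t(u)$ have norm at most $1$ and are within $\eta$ of each other. Consequently,

$$
\big|\{\Phi_{t-1}(v_i)\cdot\Phi_{t-1}(v_j)\}(v_i\cdot v_j)-\Psi_t(v_i)\cdot\Psi_t(v_j)\big|\le2\eta.
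$$

Set $a_j=(I-U_tU_t^\top)\Psi_t(v_j)$ and $g_j=a_j\cdot\Psi_t$. Then

$$
\Psi_t(v_i)\cdot\Psi_t(v_j)=\Phi_t(v_i)\cdot\Phi_t(v_j)+g_j(v_i),
$$

and $g_j$ is $2\omega$-negligible by Lemma 3. Summing first over $i$, we find

$$
E_{t-1}-E_t\le2\eta+\sum_j\alpha_j\,\Lambda\big(g_j\ell_{v_j}^{m-t}\big)\le2\eta+\Gamma(2\omega).
$$

Since $\Phi_m$ is Bessel,

$$
\|T_m-\lambda\cdot\Phi_m\|_B^2\le\|T_m\|_B^2-2|\lambda|^2+|\lambda|^2=E_0-E_m\le m\{2\eta+\Gamma(2\omega)\}.
$$

By (2.1), the squared distance from $f^{[m]}$ to the span of $H\Phi_m$ is therefore at most $2\eta+\Gamma(2\omega)$. The components of degrees $0$ and $1$ lie in the span of the $e_j$. So the squared distance from $f$ to this span is at most

$$
\sum_{m>N}\|f^{[m]}\|^2+N\{2\eta+\Gamma(2\omega)\}.
$$

Finally, $|\widehat\lambda_j-\langle f,e_j\rangle|\le2\omega_0$ on $\mathcal A$, which adds at most $4M\omega_0^2=\eta$. $\square$

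*Proof of Theorem 2.* The stopping rule ensures that each $\Psi_t$ has at most $dD^*$ entries. By Lemma 1, $\Psi_t$ has a train of width at most $W^*=d^3D^*(N+1)^2/\eta^2$. So does $\Phi_t$, on multiplying the last matrix by $U_t$. This bound is the same at every step.

Kronecker products of the matrices give a train for the product of two trains, and the widths multiply. The vector $z$ has a train of width $d$, and a monomial has one of width $1$. Thus the input of Lemma 1 has width at most $dW^*$, and each $\psi\theta$ has width at most $(W^*)^2$.

Given a train for $p\in\mathcal P_m$, we evaluate $Hp(x)$ by replacing every power $z_j^l$ by $He_l(x_j)$, multiplying the matrices and dividing by $\sqrt{m!}$. This is correct because each variable occurs in only one matrix. The weight $\alpha!$ factors over the coordinates, so Bombieri inner products of trains can also be computed one coordinate at a time. This provides the exact Gram matrices needed to construct the $e_j$.

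Each $G_t$ has at most $K=dD^*(1+dD^*)(d+1)^L$ entries. Every $\psi\theta$ has norm at most $1$ and degree at most $2N+L$. It is therefore enough to estimate each $\langle f,H(\psi\theta)\rangle$ within $\omega/\{2(2N+L)\sqrt K\}$. Also, $M\le1+d+ND^*$. The result follows from Lemma 2, applied conditionally on the past, and a union bound. $\square$

*Proof of Lemma 2.* The function $f$ is $1$-Lipschitz, so $|f(x)|\le1+|x|$. Let $R=6d/\zeta$ and $V=Yg(X)I\{|X|\le R\}$. By the Cauchy–Schwarz inequality,

$$
|\mathbb EV-\langle f,g\rangle|\le R^{-1}\{\mathbb E(1+|X|)^2|X|^2\}^{1/2}\le3d/R=\zeta/2.
$$

Moreover, $\mathbb EV^2\le(1+R)^2+1$. By Chebyshev's inequality, a mean of $O(R^2/\zeta^2)$ copies of $V$ is within $\zeta/2$ of $\mathbb EV$ with probability at least $3/4$. Take the median of $O(\log(1/\delta))$ independent such means. $\square$

## 4. Networks with biases and signed weights

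Let $s\ge1$ be a given integer. We impose two conditions.

**Condition (A).** $\min(k_+,k_-)\le s$.

**Condition (B).** The set $\{b_1,\dots,b_k\}$ has at most $s$ elements.

The values of the biases are unknown, and may be arbitrarily large or arbitrarily close to one another. The directions $v_i$ are arbitrary.

**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $\varepsilon,\delta\in(0,1/2)$, and let the network (1.1) satisfy Conditions (A) and (B). Using at most $(d/\varepsilon)^{Cs}\log(1/\delta)$ observations and operations, one can compute $\widehat f$ such that*

$$
\mathbb P\big(\|\widehat f-f\|\le\varepsilon\big)\ge1-\delta.
$$

*The procedure depends only on $d,s,\varepsilon,\delta$, and $\widehat f$ can be evaluated in $(d/\varepsilon)^{Cs}$ operations.*

Two special cases answer the questions of the Introduction.

**Corollary 1.** *Every network (1.1) of width $k$ can be learned to accuracy $\varepsilon$ in time $(d/\varepsilon)^{O(k)}$.*

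**Corollary 2.** *Every network (1.1) without biases, of any width and with at most $r$ negative weights, can be learned to accuracy $\varepsilon$ in time $(d/\varepsilon)^{O(r+1)}$.*

In Sections 4.1 and 4.2 we assume that $s\le N\le1/\eta$, and set

$$
L=8s+2,\qquad Q=d/\eta\ge2.
$$

The symbol $Q^{O(s)}$ stands for a bound $Q^{Cs}$ with an absolute constant $C$. For a polynomial $P$, we write $|P|_1$ for the sum of the absolute values of its coefficients.

### 4.1. Separating the biases from the degree

In (2.2) the effective weight of a unit changes with the degree, and can change sign. We show that $O(s)$ neighboring degrees can be combined to reproduce the effective weights at any other degree of the same parity, up to a cutoff on large biases.

Put $b_*=2\sqrt{\log(1/\eta)}$ and $\mathcal I=[-b_*-1,b_*+1]$. Let $\chi$ be the convolution of the indicator of $[-b_*-\frac12,b_*+\frac12]$ with $2s+1$ centered uniform densities on intervals of length $1/(2s+1)$. Then $\chi$ is even, of class $C^{2s}$, and takes values in $[0,1]$. It equals $1$ on $[-b_*,b_*]$ and vanishes outside $\mathcal I$. Also, $|\chi^{(l)}|\le(4s+2)^l$ for $l\le2s$.

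**Lemma 4.** *Let $\mathcal B\subset\mathbb R$ have at most $s$ elements, and let $0\le j,j'\le6N$ be integers of the same parity. There exist $a_0,\dots,a_{2s}$ with $\sum_l|a_l|\le Q^{O(s)}$ such that*

$$
\sum_{l=0}^{2s}a_l\,h_{j+2l}(b)=\chi(b)h_{j'}(b)\qquad\text{for all }b\in\mathcal B.
$$

*Proof.* Split $\mathcal B\cup(-\mathcal B)$ into the set $\mathcal B_1$ of points with $|b|\le2b_*+4$ and the remaining set $\mathcal B_2$. Define the even polynomial

$$
Z(b)=\prod_{c\in\mathcal B_2}(1-b/c).
$$

Put $\nu=j+2s$. The Christoffel–Darboux identity reads

$$
S:=\sum_{i=0}^\nu h_i^2=(\nu+1)h_\nu^2-\sqrt{\nu(\nu+1)}\,h_{\nu-1}h_{\nu+1},
$$

and $S\ge h_0^2=1$. Define

$$
F_1=\frac{(\nu+1)\,\chi h_{j'}h_\nu}{SZ},\qquad F_2=-\frac{\sqrt{\nu(\nu+1)}\,\chi h_{j'}h_{\nu-1}}{SZ}
$$

on $\mathcal I$, and extend both functions by zero. They are of class $C^{2s}$, $F_1$ is even, $F_2$ is odd, and

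$$
Z\,(F_1h_\nu+F_2h_{\nu+1})=\chi h_{j'}\quad\text{on }\mathbb R. \tag{4.1}
$$

We claim that the derivatives of $F_1$ and $F_2$ of orders $0,\dots,2s$ are bounded by $Q^{O(s)}$. By Leibniz's rule it is enough to check this on $\mathcal I$ for each factor. We have already done so for $\chi$.

* For the Hermite polynomials, $h_i'=\sqrt i\,h_{i-1}$ gives $|h_i^{(l)}(b)|\le i^{l/2}e^{b^2/4}$, and $e^{b^2/4}\le2\eta^{-2}$ on $\mathcal I$.

* The same estimate gives $|S^{(l)}|\le R^l$ on $\mathcal I$ for all $l\ge1$, with $R=Q^{O(1)}$. Since $S\ge1$, the Taylor coefficients $c_l$ of $1/S$ at a point of $\mathcal I$ satisfy $|c_0|\le1$ and $|c_l|\le\sum_{i=1}^lR^i|c_{l-i}|$. Hence $|(1/S)^{(l)}|\le l!\,(2R)^l$.

* On the complex disc of radius $b_*+2$ centered at zero we have $|Z|\ge4^{-s}$. Cauchy's estimate gives $|(1/Z)^{(l)}|\le l!\,4^s$ on $\mathcal I$.

Since $s\le Q$, the claim follows.

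Let $P_1$ and $P_2$ be the polynomials of degree less than $|\mathcal B_1|$ that interpolate $F_1$ and $F_2$ on $\mathcal B_1$; they are zero if $\mathcal B_1$ is empty. By symmetry and uniqueness, $P_1$ is even and $P_2$ is odd. In Newton's interpolation formula the divided differences are bounded by $Q^{O(s)}$, and each basis polynomial has $|\cdot|_1$ norm at most $(2b_*+5)^{2s}$. Thus $ZP_1$ and $ZP_2$ have degree at most $2s-1$ and $|\cdot|_1$ norm at most $Q^{O(s)}$.

The polynomial $Z(P_1h_\nu+P_2h_{\nu+1})$ agrees with $\chi h_{j'}$ on $\mathcal B_1$ by (4.1). It does so on $\mathcal B_2$ because both sides vanish there. Expand it by repeated use of

$$
b\,h_i(b)=\sqrt{i+1}\,h_{i+1}(b)+\sqrt i\,h_{i-1}(b).
$$

Only indices between $j$ and $j+4s$, of the parity of $j$, occur. The absolute values of the coefficients sum to at most $Q^{O(s)}$. $\square$

Set $\mu_i=w_i\varphi(b_i)\chi(b_i)$. Because $|v_i|=1$, for $p\in\mathcal P_j$ we have

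$$
\Lambda(|z|^{2l+2}p)=\sum_iw_i\varphi(b_i)h_{j+2l}(b_i)\,p(v_i).
$$

Under Condition (B), Lemma 4 therefore gives, for all $j,j'\le6N$ of the same parity and all $p\in\mathcal P_j$,

$$
\Big|\sum_i\mu_i\,h_{j'}(b_i)\,p(v_i)\Big|\le Q^{O(s)}\max_{0\le l\le2s}\big|\Lambda(|z|^{2l+2}p)\big|. \tag{4.2}
$$

The coefficients $a_l$ depend on the unknown biases, but they appear only in the analysis.

### 4.2. Control of the cancellation modulus

**Lemma 5.** *Under Conditions (A) and (B), there is an absolute constant $C_1>0$ such that*

$$
\Gamma(\tau)\le\eta+Q^{C_1s}\sqrt\tau\qquad\text{for all }0<\tau\le1.
$$

*Proof.* The modulus is the same for $f$ and $-f$, so we may assume that $r=k_-\le s$. Fix $m,t,u$ and a $\tau$-negligible $g\in\mathcal P_t$ as in the definition of $\Gamma$. Write $y_i=u\cdot v_i\in[-1,1]$.

*Low powers.* Let $0\le e\le4s$ and $0\le l\le2s$. The polynomial $|z|^{2l+2}\ell_u^e$ is a combination of monomials in $\mathcal M$, with $|\cdot|_1$ norm at most $d^{L/2}$. Apply (4.2) and (3.1), first with $p=g\ell_u^e$ and $j'=m-2$, and then with $p=g^2\ell_u^e$ and $j'=0$. We obtain

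$$
\Big|\sum_i\mu_ih_{m-2}(b_i)g(v_i)\,y_i^e\Big|\le Q^{O(s)}\tau\qquad\text{if }e\equiv m-t\pmod 2, \tag{4.3}
$$

$$
\Big|\sum_i\mu_i\,g(v_i)^2\,y_i^e\Big|\le Q^{O(s)}\tau\qquad\text{if }e\text{ is even}. \tag{4.4}
$$

*Reduction to low powers.* If $\chi(b_i)\ne1$, then $\varphi(b_i)|h_{m-2}(b_i)|\le\eta$ by (2.3). Hence

$$
|\Lambda(g\ell_u^{m-t})|\le\eta+\Big|\sum_i\mu_ih_{m-2}(b_i)g(v_i)\,y_i^{m-t}\Big|. \tag{4.5}
$$

Let

$$
P(y)=\prod_{i:\,w_i<0}(y^2-y_i^2),
$$

and divide: $y^{m-t}=R(y)+P(y)V(y)$ with $\deg R<2r$. If $r=0$, this means $P=1$ and $R=0$. Since $P$ is even, $R$ has the parity of $m-t$.

Any divided difference of order $l$ of $y^{m-t}$, at points of $[-1,1]$ with repetitions allowed, is at most $\binom{m-t}{l}\le N^l$ in absolute value. Newton's formula at the roots of $P$ expresses $R$ through such differences of order less than $2r$. It expresses $V(y)$ as one of order $2r$. Therefore

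$$
|R|_1\le\sum_{l<2r}(2N)^l\le Q^{O(s)},\qquad\max_{|y|\le1}|V(y)|\le N^{2s}.
$$

By (4.3), the contribution of $R$ to (4.5) is at most $Q^{O(s)}\tau$.

*The remainder.* We have $P(y_i)=0$ whenever $w_i<0$, and $\mu_i\ge0$ otherwise. The Cauchy–Schwarz inequality and (2.3) give

$$
\begin{aligned}
\Big|\sum_i\mu_ih_{m-2}(b_i)g(v_i)P(y_i)V(y_i)\Big|^2
&\le\Big(\sum_{w_i>0}\mu_ih_{m-2}^2(b_i)V(y_i)^2\Big)\Big(\sum_{w_i>0}\mu_i\,g(v_i)^2P(y_i)^2\Big)\\
&\le N^{4s}\sum_{i=1}^k\mu_i\,g(v_i)^2P(y_i)^2 .
\end{aligned}
$$

The polynomial $P^2$ is even, has degree at most $4s$, and satisfies $|P^2|_1\le4^s$. By (4.4), the last expression is at most $Q^{O(s)}\tau$. Substituting both contributions in (4.5) completes the proof. $\square$

### 4.3. Proof of Theorem 3

Take $N=\lceil2/\varepsilon^2\rceil$ and $\eta=\varepsilon^2/(10N)$. Since $\sum_mm\|f^{[m]}\|^2=\mathbb E|\nabla f(X)|^2\le1$,

$$
\min_{\deg p\le N}\|p-f\|^2\le1/N\le\varepsilon^2/2.
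$$

Suppose that $s\le N$. Take $L=8s+2$ and $\omega=\eta^2Q^{-2C_1s}/2$. Lemma 5 gives $\Gamma(2\omega)\le2\eta$. By Theorem 1, on the event $\mathcal A$,

$$
\|\widehat f-f\|^2\le\varepsilon^2/2+5N\eta=\varepsilon^2.
$$

Since $Q\le(d/\varepsilon)^{O(1)}$, Theorem 2 gives the stated probability and cost.

If $s>N$, perform only the final step of the procedure, with the full Hermite basis of degree at most $N$. This basis has at most $(d+1)^N\le(d/\varepsilon)^s$ elements. The squared error is at most $\varepsilon^2/2+\eta\le\varepsilon^2$, and Lemma 2 gives the cost. $\square$

**Remark.** The argument also covers some networks with many weights of both signs. Keep Condition (B), and replace (A) by the following assumption. For some even $e\le4s$ and a given $\gamma\in(0,1]$, there is an unknown $\pi\in\mathcal P_e$ with $|\pi|_1\le1$ and $w_i\pi(v_i)\ge\gamma|w_i|$ for all $i$. Then (4.2), with $p=g^2\pi$ and $j'=0$, yields

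$$
\sum_i|\mu_i|g(v_i)^2\le Q^{O(s)}\tau/\gamma .
$$

The Cauchy–Schwarz inequality in (4.5) now gives $\Gamma(\tau)\le\eta+Q^{O(s)}\sqrt{\tau/\gamma}$. So Theorem 3 holds with the cost multiplied by $\gamma^{-O(1)}$.

## 5. Optimality of the exponent

A *correlational algorithm* with parameters $(K,\zeta)$ chooses adaptively at most $K$ functions $g$ with $\|g\|\le1$. For each of them it receives a number within $\zeta$ of $\langle f,g\rangle$. It *learns* a class to accuracy $\varepsilon$ if, for every $f$ in the class and all admissible answers, its output is within $\varepsilon$ of $f$ with probability at least $2/3$.

The estimator of Theorem 3 is of this type, with $K/\zeta^2\le(d/\varepsilon)^{O(s)}$. The next theorem shows that this is the right order. It says nothing about algorithms outside this model.

**Theorem 4.** (i) *Let $s\ge2$, $d\ge s+2$ and $\varepsilon\le(4s)^{-8}$. A correlational algorithm that learns the networks (1.1) of width $2s$ with zero biases to accuracy $\varepsilon$ must satisfy*

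$$
K/\zeta^2\ge\tfrac13(d/\varepsilon)^{s/8}.
$$

(ii) *For every $s\ge1$ there is $c_s>0$ such that the following holds for $d\ge1/c_s$ and $\varepsilon\le c_sd^{-1/2}$. A correlational algorithm that learns the networks (1.1) with $2ds$ positive weights and at most $s$ distinct biases to accuracy $\varepsilon$ must satisfy*

$$
K/\zeta^2\ge c_sd^{s+1}.
$$

Both classes satisfy Conditions (A) and (B). The first has a single bias and the second has no negative weight, so each of the two parameters alone forces the exponent to grow.

Part (i) refines the planar construction of [12] by concentrating the directions in a small angle, which produces the dependence on $\varepsilon$. Averaging over rotations is used in a similar way in [1]. The use of Gaussian quadrature in part (ii) follows [13].

*Proof.* Let $O$ be a Haar distributed orthogonal matrix. In each case we construct networks $f_O=f^0+r_O$, with $f^0$ fixed, such that

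$$
\|r_O\|=\varrho\ge2\varepsilon,\qquad \kappa:=\sup_{\|g\|\le1}\mathbb E\langle r_O,g\rangle^2\le\varrho^2/4. \tag{5.1}
$$

We first show that (5.1) implies $K/\zeta^2\ge1/(3\kappa)$. Answer $\langle f^0,g\rangle$ whenever this is admissible, and condition on the internal randomness of the algorithm. Along these answers, the queries and the output $f^0+\widehat r$ do not depend on $O$. By Markov's inequality, one of the answers is inadmissible with probability at most $K\kappa/\zeta^2$.

If $\|\widehat r-r_O\|\le\varrho/2$, then $\widehat r\ne0$ and $\langle r_O,\widehat r/\|\widehat r\|\rangle^2\ge3\varrho^2/4$. This has probability at most $1/3$. Hence $2/3\le K\kappa/\zeta^2+1/3$, as required.

*Construction for* (i). Let $J$ be the largest even integer not exceeding $(2\pi\varepsilon)^{-1/2}$, and put $\beta=\pi/J$. Then $\beta\le16\sqrt\varepsilon$, so that $s^2\beta\le\varepsilon^{1/4}$. The polynomial

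$$
P(y)=\prod_{|a|<s}\frac{y-e^{\mathrm ia\beta}}2=\sum_{j=0}^{2s-1}p_jy^j
$$

has real coefficients and $|P|_1\le1$. Set

$$
f(x)=\sum_jp_j\,(x_1\cos j\beta+x_2\sin j\beta)_+,\qquad f^0=0,\qquad r_O=f\circ O.
$$

The Fourier coefficients of $(\cos\vartheta)_+$ at the frequencies $\pm J$ have modulus $1/\{\pi(J^2-1)\}$. In the angular part of $f$ they are multiplied by $P(-1)$, and

$$
|P(-1)|=\prod_{|a|<s}\cos(a\beta/2)\ge1-s^3\beta^2/12\ge1/2.
$$

The squared radius in the plane has mean $2$. Parseval's identity therefore gives $\varrho=\|f\|\ge1/(\pi J^2)\ge2\varepsilon$.

The functions that are positively homogeneous of degree one form a closed subspace of $L_2(N(0,I_d))$. It is the orthogonal sum of copies $\mathcal H_l$ of the spaces of spherical harmonics of degree $l$. Let $f_l$ and $g_l$ be the projections of $f$ and $g$ on $\mathcal H_l$. Schur's orthogonality relations give

$$
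\mathbb E\langle r_O,g\rangle^2=\sum_l\frac{\|f_l\|^2\|g_l\|^2}{\dim\mathcal H_l},\qquad\text{so that}\qquad\kappa\le\sup_l\frac{\|f_l\|^2}{\dim\mathcal H_l}.
$$

We have $f=P(\mathcal R)(x_1)_+$, where $\mathcal R$ is the unitary operator induced by the planar rotation through $\beta$. Its eigenvalues on $\mathcal H_l$ are of the form $e^{\mathrm ia\beta}$ with $|a|\le l$. It follows that $f_l=0$ for $l<s$, while for $l\ge s$

$$
\|f_l\|^2\le\min(1,l\beta)^{4s-2}\le(l\beta)^{s/2}.
$$

Since $l\ge s$ and $d-2\ge s\ge2$,

$$
\dim\mathcal H_l\ge\binom{l+d-2}l\ge\max\{6,\,(d/s)^s,\,(l/s)^s\}\ge(dl/s^2)^{s/2}.
$$

Thus $\kappa\le\varrho^2/6$, which gives (5.1), and $\kappa\le(s^2\beta/d)^{s/2}\le(\varepsilon/d)^{s/8}$. This proves (i).

*Construction for* (ii). Let $b_j$ and $\pi_j>0$, $j\le s$, be the nodes and weights of the Gauss quadrature for $N(0,1)$. It is exact up to degree $2s-1$. Put $A=\sum_j\pi_j/\varphi(b_j)$ and

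$$
\sigma(y)=\sum_{j=1}^s\frac{\pi_j}{2A\varphi(b_j)}\{(y-b_j)_++(-y-b_j)_+\}.
$$

By the formula preceding (2.1), $\sigma(y)=c+y^2/(2A)+\rho(y)$, where $\rho$ has only Hermite degrees at least $2s+2$. Also $\rho\ne0$, because $\sigma$ is piecewise linear.

Let $o_1,\dots,o_d$ be the rows of $O$, and put

$$
f_O(x)=d^{-1}\sum_i\sigma(o_i\cdot x)-\sigma(0).
$$

This network is in the required class. Since $\sum_i(o_i\cdot x)^2=|x|^2$, it has the form $f^0+r_O$ with

$$
r_O(x)=d^{-1}\sum_i\rho(o_i\cdot x),\qquad\varrho^2=\|\rho\|^2/d.
$$

Write $\rho_o(x)=\rho(o\cdot x)$, and let $o,o'$ be independent and uniform on the sphere. For $\|g\|\le1$, the inequalities of Jensen and Cauchy–Schwarz give

$$
\mathbb E\langle r_O,g\rangle^2\le\langle\mathbb E\,\rho_o\otimes\rho_o,\;g\otimes g\rangle\le\{\mathbb E\langle\rho_o,\rho_{o'}\rangle^2\}^{1/2}\le\|\rho\|^2\{\mathbb E(o\cdot o')^{4s+4}\}^{1/2}\le C_sd^{-s-1},
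$$

where $C_s$ depends only on $s$. For small enough $c_s$, (5.1) holds and (ii) follows. $\square$

## Appendix

*Proof of Lemma 1.* Identify $p\in\mathcal P_t$ isometrically with the array $(p_\alpha\sqrt{\alpha!/t!})_\alpha\in(\mathbb R^{t+1})^{\otimes d}$, whose entries with $|\alpha|\ne t$ are zero. For $|u|=1$, the array $k_u$ of $\ell_u^t$ has norm $1$ and entries

$$
\sqrt{t!/\alpha!}\;u^\alpha\, I\{|\alpha|=t\}.
$$

Stack the entries of $\Psi$ into an array $Z_0\in(\mathbb R^{t+1})^{\otimes d}\otimes\mathbb R^D$. Its squared norm is at most $D$. The *$j$th unfolding* of such an array is the matrix whose rows are indexed by $(\alpha_1,\dots,\alpha_j)$ and whose columns carry the other indices.

Put $\vartheta=\eta/(d\sqrt{t+1})$. For $j=1,\dots,d$, let $\Pi_j$ be the orthogonal projector on the left singular vectors of the $j$th unfolding of $Z_{j-1}$ with singular values above $\vartheta$. Set $Z_j=(\Pi_j\otimes I)Z_{j-1}$. Define $\Psi'$ by keeping the entries of $Z_d$ with $|\alpha|=t$.

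*The Bessel property.* The array of $a\cdot\Psi'$ is obtained from that of $a\cdot\Psi$ by a product of orthogonal projectors. Hence $\Psi'$ is Bessel.

*The error.* Let $|a|=|u|=1$. Splitting according to the value of $\alpha_1+\dots+\alpha_j$ shows that the $j$th unfolding of $k_u\otimes a$ has rank at most $t+1$. Its nuclear norm is therefore at most $\sqrt{t+1}$. The $j$th unfolding of $Z_{j-1}-Z_j$ has operator norm at most $\vartheta$. Since $k_u$ is supported on $|\alpha|=t$,

$$
|a\cdot\{\Psi(u)-\Psi'(u)\}|=|\langle Z_0-Z_d,\,k_u\otimes a\rangle|\le d\vartheta\sqrt{t+1}=\eta.
$$

*The width.* The norms of the $Z_j$ do not increase, so each $\Pi_j$ has rank at most $D/\vartheta^2$. The range of $\Pi_j$ lies in $\operatorname{range}(\Pi_{j-1})\otimes\mathbb R^{t+1}$. Express an orthonormal basis of each range in terms of the preceding one, and express $Z_d$ in the last basis. This gives a train for $Z_d$ of width at most $D/\vartheta^2$.

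The restriction to $|\alpha|=t$ is imposed by recording the partial sum $\alpha_1+\dots+\alpha_j$ in the matrix index. This multiplies the width by at most $t+1$, which gives the stated bound. The scaling $\sqrt{t!/\alpha!}$ factors over the coordinates and does not change the width.

*The cost.* The array $Z_{j-1}$ is obtained from $Z_0$ by acting on the first $j-1$ indices only. It therefore has a train whose last $d-j+1$ factors are those of $Z_0$, and $\Pi_{j-1}$ has rank at most $W$. In the basis of $\operatorname{range}(\Pi_{j-1})\otimes\mathbb R^{t+1}$, the $j$th unfolding of $Z_{j-1}$ has at most $W(t+1)$ rows. Their Gram matrix is computed by summing over the remaining indices one at a time, from the right. Its eigendecomposition gives $\Pi_j$. All these steps take polynomial time. $\square$
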